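# Beating factor two for directed diameter: the exponent is 4/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** The diameter of a graph with $m$ edges can be 2-approximated in near-linear time. In undirected graphs, every $\varepsilon>0$ allows some ratio below 2 in time $m^{1+\varepsilon}$, up to a small additive error. Whether the same holds in directed graphs has been open since 2016.

We give a deterministic combinatorial $(2-\delta)$-approximation for weighted directed graphs in time $\tilde O(m^{4/3+\delta/2})$, for every fixed $0<\delta\le 1/4$. We prove that under the All-Nodes $k$-Cycle Hypothesis every $(2-\delta)$-approximation needs time $m^{4/3-o(1)}$, however small $\delta$ is, even without weights. Under that hypothesis, directed diameter is therefore strictly harder than undirected diameter, and the optimal exponent jumps from $4/3$ to $1$ at ratio 2. We also give the first algorithm for sparse undirected graphs with ratio below $7/4$ and exponent below $3/2$.

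## 1. Introduction

The diameter of $G$ is $\operatorname{diam}=\max_{a,b}d(a,b)$. A $c$-approximation is a number between $\operatorname{diam}/c$ and $\operatorname{diam}$. Weights are nonnegative integers bounded by a polynomial in $m$, and $\tilde O$ hides polylogarithmic factors.

### Previous results

**Algorithms.** Searching from and to one vertex gives ratio 2 in time $\tilde O(m)$. Ratio $3/2$ takes time $\tilde O(m^{3/2})$ [ACIM99, RV13, CLR+14].

For *undirected* graphs, Cairo, Grossi and Rizzi [CGR16] obtain ratio $2-2^{-k}$, with a small additive error, in time $\tilde O(m^{1+1/(k+1)})$. Kirkpatrick, Roditty, Qi and Vassilevska Williams [KRQV26] derandomized this scheme and added a new point for denser graphs. For sparse graphs it has not been improved.

For *directed* graphs, the only algorithms with ratio below 2 and exponent below $3/2$ are due to Abboud, Dalirrooyfard, Li and Vassilevska Williams [ADLV23]. They are randomized and use fast matrix multiplication. Their exponent is $1+\frac{\omega+1}{\omega+5}$ at ratio $7/4+\varepsilon$, and it decreases to $1+\frac{2}{7-\omega}$ as the ratio tends to 2. It stays above $7/5$ even if $\omega=2$. That paper leaves open whether a combinatorial algorithm can beat $m^{3/2}$.

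**Lower bounds.** Following [RV13, BRS+18, Bon21], Dalirrooyfard and Wein [DW21] and independently Li [Li21] proved that ratio $2-1/k-\varepsilon$ needs time $m^{1+1/(k-1)-o(1)}$ in directed graphs. The same bound holds in undirected graphs [DLV21]. These bounds were stated under SETH, whose refutation was announced in October 2026. They still hold under the $k$-Orthogonal Vectors ($k$-OV) hypothesis, which remains open (see [Chu26]).

As the ratio tends to 2, these lower bounds tend to linear time. So the known results placed the exponent of beating 2 in directed graphs only between $1$ and $1+\frac2{7-\omega}$. Whether directed diameter is truly harder than undirected diameter is called the main open question for directed diameter algorithms in [ADLV23]; see also [RV19].

### New results

**Theorem 1.** For every integer $k\ge2$, a deterministic algorithm computes a $(2-\frac1{2k})$-approximation of the diameter of a weighted directed graph in time
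$$\tilde O\big(k\cdot m^{\frac43+\frac1{9k-3}}\big).$$
It does not use matrix multiplication.

The case $k=2$ gives ratio $7/4$ in time $\tilde O(m^{7/5})$. This alone beats every algorithm of [ADLV23], whatever the value of $\omega$. The case $k=\lceil\log m\rceil$ gives a ratio strictly below 2 in time $\tilde O(m^{4/3})$.

For the lower bound we use a hypothesis that [ADLV23] introduced to study roundtrip diameter. We write $\kappa$ for the cycle length. In **All-Nodes $\kappa$-Cycle**, the input is a directed graph with parts $V_1,\dots,V_\kappa$ whose edges go from each part to the cyclically next one. The task is to decide whether every vertex of $V_1$ lies on a $\kappa$-cycle.

**Hypothesis** [ADLV23]**.** For every $\varepsilon>0$ there is a $\kappa$ such that All-Nodes $\kappa$-Cycle cannot be solved in time $O(n^{2-\varepsilon})$ on graphs with $n$ vertices and $n^{1+o(1)}$ edges.

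**Theorem 2.** Under the Hypothesis, for no $\varepsilon>0$ can either of the following be done in time $O(m^{4/3-\varepsilon})$.

1. Distinguishing diameter at most 2 from diameter at least 4 in directed graphs with weights in $\{0,1\}$.
2. Computing a $(2-\delta)$-approximation in unweighted directed graphs, even with a constant additive error. Here $\delta>0$ may be any constant, or even $m^{-o(1)}$.

The reduction is deterministic. It applies to randomized algorithms if the Hypothesis is assumed for them. Taking $k=\lfloor 1/(2\delta)\rfloor$ in Theorem 1 gives our main conclusion.

**Corollary.** Let $e(\delta)$ be the infimum of the exponents of $(2-\delta)$-approximation algorithms for directed diameter, weighted or unweighted. Under the Hypothesis, for $0<\delta\le1/4$,
$$\tfrac43\ \le\ e(\delta)\ \le\ \tfrac43+\tfrac\delta2 .$$

Separating directed from undirected graphs needs much less than the Hypothesis. For constants $\delta>0$ and $c\ge1$, our reduction turns an $O(m^c)$-time $(2-\delta)$-approximation into an $O(M^{3c/2})$-time algorithm for All-Nodes $\kappa$-Cycle on inputs of size $M$. So the separation holds as soon as that problem has exponent above $3/2$ for a single $\kappa$.

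Our method also improves the undirected tradeoff, where no ratio below $7/4$ was known with exponent below $3/2$.

**Theorem 3.** For every fixed $\varepsilon>0$, a deterministic algorithm computes a $(19/11+\varepsilon)$-approximation of the diameter of a weighted undirected graph in time $\tilde O(m^{1.49})$.

### Ideas used from earlier work

Steps 1 and 2 of our algorithm, and the plan of intersecting out-balls with in-balls, follow [ADLV23]. Lemma 4 is related to the small-cluster constructions of [TZ01, KRQV26] and to the covering arguments of [Li21]. What is new in the algorithm is that it bounds the *overlap* of the balls, and does so repeatedly on one side.

The edges that return to a source in our reduction are inspired by the back edges of [DW21, Li21]. The row-and-column construction is new. Section 5 uses the pivots and bunches of Thorup and Zwick [TZ05].

## 2. Preliminaries

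We may assume that the diameter is finite and positive, since this is easy to test.

**Bounded degree.** Replace each vertex by a cycle of weight-0 edges, with one node for each incident edge. This standard step preserves the diameter. In Sections 3 and 5 the graph therefore has $N=O(m)$ vertices and bounded degree.

Write $\mathrm{Out}(x,r)=\{u:d(x,u)\le r\}$ and $\mathrm{In}(x,r)=\{u:d(u,x)\le r\}$. A truncated Dijkstra search lists the $b$ nearest vertices of such a ball, or the whole ball if it is smaller, with their distances, in time $\tilde O(b)$.

**Hitting sets.** Given $O(N)$ subsets of size $b$ of a set $U$ of vertices, the greedy algorithm finds a set of size $O((|U|/b)\log N)$ meeting all of them, in time $\tilde O(Nb)$.

**Tests.** A *$c$-test* receives an integer $D\ge1$ and outputs a true statement, either LARGE ($\operatorname{diam}>D$) or SMALL ($\operatorname{diam}\le cD$).

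A $c$-approximation needs only $O(\log m)$ tests. Keep integers $lo,hi$ with $lo<\operatorname{diam}\le c\cdot hi$, starting from 0 and the total edge weight. Test the midpoint and update one of them. When $hi=lo+1$, we have $hi\le\operatorname{diam}\le c\cdot hi$.

## 3. The algorithm

### Thinning a family of balls

If many balls share a vertex, that vertex can stand in for all their centers. The next lemma applies this until the remaining balls overlap little.

**Lemma 4 (thinning).** Given a set $X$ of vertices and reals $r\ge0$ and $L\ge1$, in time $\tilde O(NL)$ we can compute a subset $X'\subseteq X$, a vertex set $Y$, and the balls $\mathrm{Out}(x,r)$ with their distances for all $x\in X'$, such that:

- (a) $|Y|\le|X|/L$;
- (b) every $x\in X\setminus X'$ has $d(x,y)\le r$ for some $y\in Y$;
- (c) every vertex lies in $O(L\log N)$ of the balls $\mathrm{Out}(x,r)$, $x\in X'$.

The same holds for in-balls, with $d(y,x)\le r$ in (b).

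*Proof.* Start with $U=X$ and $X'=Y=\emptyset$. While $U\neq\emptyset$, perform the following round. Let $n_0$ be the size of $U$ at its start, and let $b=\lceil 2NL/n_0\rceil$.

1. For each $x\in U$, compute a list $P(x)$ of $\min(b,|\mathrm{Out}(x,r)|)$ vertices of $\mathrm{Out}(x,r)$.
2. Go through all vertices $y$. If $y\in P(x)$ for at least $L$ elements $x$ still in $U$, add $y$ to $Y$ and delete all these $x$ from $U$.
3. Move every remaining $x$ with $|P(x)|<b$ from $U$ to $X'$. For such $x$ we have $P(x)=\mathrm{Out}(x,r)$.

After step 2, every vertex lies in fewer than $L$ of the remaining lists. Their total length is thus below $NL$, so fewer than $NL/b\le n_0/2$ of them have length $b$. Hence each round halves $U$, and there are $O(\log N)$ rounds.

Each round adds to $X'$ fewer than $L$ balls containing any given vertex, which gives (c). Properties (a) and (b) follow from step 2. The lists of one round have total length at most $n_0b=O(NL)$. Indexing them by vertex, the round takes time $\tilde O(NL)$. For in-balls, reverse the edges. ∎

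### The test

Put $\lambda=D/(2k)$ and $h=\lceil N^{k/(3k-1)}\rceil$. We must establish either $\operatorname{diam}>D$ or $\operatorname{diam}\le 2D-\lambda$.

To *probe* a vertex $c$, compute all distances from and to $c$, and stop with LARGE if one exceeds $D$. If $c$ is probed without stopping, then for all $a,b$,
$$d(a,c)\le D-\lambda\quad\text{or}\quad d(c,b)\le D-\lambda\qquad\Longrightarrow\qquad d(a,b)\le 2D-\lambda.\tag{1}$$

**Step 1.** Check whether some ball $\mathrm{Out}(v,\lambda)$ or $\mathrm{In}(v,\lambda)$ has fewer than $h$ vertices. If so, take one such ball, probe its vertices and all their in- and out-neighbors, and stop with SMALL.

**Step 2.** Otherwise, compute a set $S$ of size $O((N/h)\log N)$ meeting all these $2N$ balls. Put $Q=\max(1,|S|/h)$.

**Step 3.** Apply Lemma 4 to the out-balls of $S$, with radius $D-2\lambda$ and parameter $Q$. This gives $S'\subseteq S$ and $Y$. Probe every vertex of $Y$.

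**Step 4.** Put $L=Q^{1/(k-1)}$ and $T_0=S$. For $j=0,\dots,k-2$, apply Lemma 4 to the in-balls of $T_j$, with radius $2\lambda$ and parameter $L$. Call the retained subset $T_j'\subseteq T_j$ and the new set $T_{j+1}$. Probe every vertex of $T_{k-1}$. Put $T'=T_0'\cup\dots\cup T'_{k-2}$.

**Step 5.** Consider each pair $(u,u')$ that is an edge or has $u=u'$. Let $w(u,u')$ be its weight, taken to be 0 when $u=u'$. For every $s\in S'$ with $u\in\mathrm{Out}(s,D-2\lambda)$ and every $t\in T'$ with $u'\in\mathrm{In}(t,2\lambda)$, mark $(s,t)$ if
$$d(s,u)+w(u,u')+d(u',t)\le D.$$
Output SMALL if all of $S'\times T'$ is marked, and LARGE otherwise.

### Correctness

A probe that outputs LARGE is clearly correct.

*Step 1 is correct.* By symmetry, suppose the small ball is $\mathrm{Out}(v,\lambda)$. Fix $a,b$. If $b$ is in the ball, it was probed, so $d(a,b)\le D$. Otherwise, let $c$ be the first vertex outside the ball on a shortest path from $v$ to $b$. Both $v$ and $c$ were probed. Hence $d(c,b)=d(v,b)-d(v,c)<D-\lambda$, and (1) applies.

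*A pair $(s,t)\in S'\times T'$ is marked if and only if $d(s,t)\le D$.* A marked pair has a walk of length at most $D$. Conversely, suppose $d(s,t)\le D$. Let $u$ be the last vertex of $\mathrm{Out}(s,D-2\lambda)$ on a shortest path from $s$ to $t$. If $u=t$, take $u'=t$. Otherwise, let $u'$ be the next vertex on the path. Then $d(s,u')>D-2\lambda$, so $d(u',t)<2\lambda$. In both cases $(u,u')$ marks $(s,t)$. In particular, LARGE in Step 5 is correct.

*SMALL in Step 5 is correct.* Fix $a,b$, and choose $s\in S$ with $d(a,s)\le\lambda$. If $s\notin S'$, then some $y\in Y$ has $d(a,y)\le\lambda+(D-2\lambda)=D-\lambda$, and (1) applies. So assume $s\in S'$.

Choose $t_0\in T_0$ with $d(t_0,b)\le\lambda$. As long as $j\le k-2$ and $t_j\notin T_j'$, Lemma 4(b) gives $t_{j+1}\in T_{j+1}$ with $d(t_{j+1},t_j)\le2\lambda$. Thus $d(t_j,b)\le(2j+1)\lambda$ for every $t_j$ so defined.

If the sequence reaches $t_{k-1}$, that vertex was probed and $d(t_{k-1},b)\le D-\lambda$, so (1) applies. Otherwise $t_j\in T'$ for some $j\le k-2$. Then $(s,t_j)$ is marked, and
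$$d(a,b)\le\lambda+D+(2k-3)\lambda<2D-\lambda .$$

### Running time

Lemma 4(a) gives $|Y|\le|S|/Q\le h$ and $|T_{k-1}|\le|S|/L^{k-1}\le h$. So there are $O(h)$ probes. The probes and Steps 1 and 2 take time $\tilde O(Nh)$. Next,
$$Q=\tilde O(N/h^2)=\tilde O\big(N^{\frac{k-1}{3k-1}}\big),\qquad L=\tilde O\big(N^{\frac1{3k-1}}\big),\qquad QL=\tilde O(h).$$
The calls to Lemma 4 take time $\tilde O(NQ+kNL)$.

In Step 5 there are $O(N)$ pairs $(u,u')$. By Lemma 4(c), each has $\tilde O(Q)$ choices of $s$ and $\tilde O(kL)$ choices of $t$, which we read from the balls indexed by vertex. We sort the marked pairs and compare the number of distinct ones with $|S'||T'|$. This takes time $\tilde O(kNQL)$.

The total is $\tilde O(kNh)$. Since $1+\frac{k}{3k-1}=\frac43+\frac1{9k-3}$, Theorem 1 follows. ∎

## 4. The lower bound

We reduce from a more general problem: given a directed graph $H$ and $p$ ordered pairs of vertices, is every pair joined by a path?

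The difficulty is that the vertices of $H$ must themselves be close to everything, and edges added for that purpose create shortcuts. We arrange the pairs in a square grid and use one copy of $H$ for each row and each column. A vertex in a row's copy reaches the rest of the graph through a source that remembers only that row. This source is tested in turn inside the *column* copies, and symmetrically. A row and a column determine a pair, so the tests lose no information, although there are only $O(\sqrt p)$ copies.

**Proposition 5.** Let $H$ be a directed graph with $M$ vertices and edges in total, given with a list of $p$ ordered pairs of vertices. Let $R\ge1$ be an integer. In time $O(M\sqrt p+Rp^{3/2})$ we can build a directed graph $G$, with each edge designated *free* or *paid*, such that:

- (a) If every listed pair is joined in $H$ by a path of at most $\kappa$ edges, then every ordered pair of vertices of $G$ is joined by a walk with $2R$ paid edges and at most $\kappa+4$ free edges.
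- (b) If some listed pair is joined by no path in $H$, then $G$ has vertices $s,t$ such that every path from $s$ to $t$ has at least $4R$ paid edges.

### Construction

Let $q=\max(2,\lceil\sqrt p\rceil)$. Repeating pairs if necessary, index them by the points $u$ of the grid $[q]^2$, and write $(u^-,u^+)$ for the pair of $u$. A *line* is a row or a column. A *flat* is a line or a one-point set.

The *base vertices* of $G$ are:

- a *source* $s_F$ and a *sink* $t_F$ for every flat $F$ (these are only names, and both will have incoming and outgoing edges);
- a copy $H_\ell$ of $H$ for every line $\ell$, whose edges are free;
- a *connector* $c_{\ell,\ell'}$ for every ordered pair of distinct parallel lines;
- one further vertex $z$.

Write $u^\pm_\ell$ for the copy of $u^\pm$ in $H_\ell$. Add the following directed *links*.

- **(L1)** $s_F\to u^-_\ell$ and $u^+_\ell\to t_F$, for every flat $F$ and line $\ell$ with $F\cap\ell=\{u\}$.
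- **(L2)** $s_F\to c_{\ell,\ell'}$ for every flat $F\subseteq\ell$, and $c_{\ell,\ell'}\to t_{F'}$ for every flat $F'\subseteq\ell'$.
- **(L3)** $s_\ell\to z$ and $z\to t_\ell$ for every line $\ell$.

Each link is realized as a path of $R$ paid edges with $R-1$ new *inner* vertices.

Finally, give every vertex $x$ two labels:

| $x$ | $\mathrm{out}(x)$ | $\mathrm{in}(x)$ |
|---|---|---|
| $s_F$ | $s_F$ | $z$ |
| $t_F$ | $z$ | $t_F$ |
| $z$ | $z$ | $z$ |
| vertex of $H_\ell$ | $s_\ell$ | $t_\ell$ |
| $c_{\ell,\ell'}$ | $s_\ell$ | $t_{\ell'}$ |
| inner vertex of a link $y\to y'$ | $\mathrm{out}(y)$ | $\mathrm{in}(y')$ |

Add the free edges $x\to\mathrm{out}(x)$ and $\mathrm{in}(x)\to x$, omitting loops.

There are $2q$ copies of $H$. There are $O(q^2)$ links of type (L1), $O(q^3)$ of type (L2), and $O(q)$ of type (L3). So $G$ has size $O(qM+Rq^3)$ and can be built in that time.

### Proof of (a)

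The vertex $z$ has a free edge to every source and from every sink. Hence every vertex reaches some source by at most two free edges, and is reached from some sink by at most two free edges. It remains to join each $s_F$ to each $t_{F'}$ using two links and at most $\kappa$ free edges.

- If $F$ and $F'$ are both lines, use $s_F\to z\to t_{F'}$.
- If $F$ and $F'$ are disjoint, they lie in distinct parallel lines $\ell\supseteq F$ and $\ell'\supseteq F'$. Use $s_F\to c_{\ell,\ell'}\to t_{F'}$.
- Otherwise, one of them is a point $\{u\}$ contained in the other. At most one of them is a line, so some line $\ell$ through $u$ differs from both. Then $F\cap\ell=F'\cap\ell=\{u\}$. Use the link $s_F\to u^-_\ell$, a path to $u^+_\ell$ inside $H_\ell$, and the link $u^+_\ell\to t_{F'}$. ∎

### Proof of (b)

Suppose $v^-$ does not reach $v^+$ in $H$. Define a potential $\varphi$ on the base vertices:

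| $x$ | $\varphi(x)$ |
|---|---|
| $s_F$ | $0$ if $F=\{v\}$; $1$ if $F$ is a line through $v$; $2$ if $v\notin F$ |
| $t_F$ | $4-\varphi(s_F)$ |
| $z$ | $2$ |
| $c_{\ell,\ell'}$ | $1$ if $v\in\ell$; $3$ if $v\in\ell'$; $2$ otherwise |
| vertex of $H_\ell$, $v\notin\ell$ | $2$ |
| vertex of $H_\ell$, $v\in\ell$ | $1$ if reachable from $v^-_\ell$ within $H_\ell$; $3$ otherwise |

The value on connectors is well defined because $\ell$ and $\ell'$ are disjoint. We check three properties.

**(P1)** *The potential does not increase along an edge of $H_\ell$.* If $v\notin \ell$ it is constant on $H_\ell$. If $v\in\ell$, no edge of $H_\ell$ leaves the set reachable from $v^-_\ell$.

**(P2)** *$\varphi(\mathrm{out}(x))\le\varphi(x)\le\varphi(\mathrm{in}(x))$.* For sources, sinks and $z$, this holds because $\varphi(s_F)\le2\le\varphi(t_F)$. For $x\in H_\ell$ it reads $1\le\varphi(x)\le3$ if $v\in\ell$, and $2\le2\le2$ otherwise. For a connector the three cases read $1\le1\le2$, $2\le3\le3$ and $2\le2\le2$.

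**(P3)** *Every link $y\to y'$ has $\varphi(y')\le\varphi(y)+1$.*

- *(L1) with $v\notin\ell$.* Since $F$ meets $\ell$, we have $F\ne\{v\}$. So $\varphi(s_F)\ge1$ and $\varphi(t_F)\le3$, while $\varphi=2$ on $H_\ell$.
- *(L1) with $v\in\ell$ and $u\ne v$.* Since $F\cap\ell=\{u\}$, we have $v\notin F$. So $\varphi(s_F)=\varphi(t_F)=2$, while $1\le\varphi\le3$ on $H_\ell$.
- *(L1) with $u=v$.* Here $\varphi(v^-_\ell)=1$, and $\varphi(v^+_\ell)=3$ by our assumption on $v$. Also $\varphi(s_F)\ge0$ and $\varphi(t_F)\le4$.
- *(L2), $s_F\to c_{\ell,\ell'}$.* If $v\in\ell$, the head has potential 1. Otherwise the tail has potential 2 and the head at most 3.
- *(L2), $c_{\ell,\ell'}\to t_{F'}$.* If $v\in\ell'$, the tail has potential 3. Otherwise the head has potential 2 and the tail at least 1.
- *(L3).* We have $\varphi(s_\ell)\ge1$, $\varphi(z)=2$ and $\varphi(t_\ell)\le3$.

Now extend $\varphi$ to the inner vertices of each link $y\to y'$.

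If $\varphi(y)\le\varphi(y')$, interpolate linearly. By (P3), each paid edge raises $\varphi$ by at most $1/R$. Each inner vertex $x$ satisfies (P2), because
$$\varphi(\mathrm{out}(y))\le\varphi(y)\le\varphi(x)\le\varphi(y')\le\varphi(\mathrm{in}(y')).$$

If $\varphi(y)>\varphi(y')$, give all inner vertices potential 2. The tail $y$ is not a sink, so $\varphi(y)\le3$. The head $y'$ is not a source, so $\varphi(y')\ge1$. Both values are integers, hence $\varphi(y)\ge2\ge\varphi(y')$, and $\varphi$ does not increase along the path. Property (P2) holds because all out-labels have potential at most 2 and all in-labels at least 2.

So no free edge raises $\varphi$, and each paid edge raises it by at most $1/R$. Since $\varphi(s_{\{v\}})=0$ and $\varphi(t_{\{v\}})=4$, every path from $s_{\{v\}}$ to $t_{\{v\}}$ has at least $4R$ paid edges. ∎

### Proof of Theorem 2

We may assume $\varepsilon\le1/3$. Take an instance of All-Nodes $\kappa$-Cycle with $n$ vertices and $n^{1+o(1)}$ edges. Split each $u\in V_1$ into $u^-$, which keeps the outgoing edges, and $u^+$, which keeps the incoming edges. The result is a layered acyclic graph $H$. In it, $u^-$ reaches $u^+$ if and only if $u$ was on a $\kappa$-cycle, and any such path has $\kappa$ edges. Apply Proposition 5 with $p\le n$ and $M=n^{1+o(1)}$.

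For part 1, take $R=1$, and give free edges weight 0 and paid edges weight 1. The diameter is at most 2 on yes-instances and at least 4 on no-instances.

For part 2, take $R=\lceil n^{\varepsilon/2}\rceil$ and give every edge weight 1. The diameter is at most $2R+\kappa+4$ on yes-instances and at least $4R$ on no-instances. Since $\delta R\to\infty$, for large $n$ we have $(2-\delta)(2R+O(1))<4R$. So the approximation distinguishes the two cases.

In both parts $m\le n^{3/2+\varepsilon/2+o(1)}$. Since $(\frac32+\frac\varepsilon2)(\frac43-\varepsilon)<2-\frac{5\varepsilon}6$, we would solve All-Nodes $\kappa$-Cycle in time $O(n^{2-\varepsilon/2})$ for every fixed $\kappa$. This contradicts the Hypothesis. ∎

When $\delta$ is constant, a constant $R$ suffices and $m=O(M^{3/2})$. This gives the $O(M^{3c/2})$ bound stated in the introduction.

**Remark.** Li [Li21] gave a barrier to improving the $k$-OV lower bounds: approximate upper bounds on the diameter can be verified quickly with nondeterminism. The barrier does not affect our reduction, because yes-instances of All-Nodes $\kappa$-Cycle can also be verified quickly, from a list of the cycles.

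## 5. Undirected graphs: proof of Theorem 3

Put $\mu=D/11$, $\lambda=3\mu$ and $h=\lceil N^{0.49}\rceil$. We give a test for which SMALL means $\operatorname{diam}\le(19+2\varepsilon)\mu$.

Run Steps 1–3 of Section 3. Their analysis holds for any $0\le\lambda\le D/2$, and here $2D-\lambda=19\mu$. They take time $\tilde O(N^{1.49})$. If they do not stop, we have $|S'|=\tilde O(N^{0.51})$ and $Q=\tilde O(N^{0.02})$. We also know the ball $B(s)$ of radius $5\mu$ around each $s\in S'$.

Any two vertices $a,b$ are within $3\mu$ of some $s,t\in S$ respectively. If $s$ or $t$ is outside $S'$, then $d(a,b)\le19\mu$ by (1). So it suffices to compute, for all $s,t\in S'$, an estimate $\hat d(s,t)\ge d(s,t)$ such that
$$d(s,t)\le11\mu\quad\Longrightarrow\quad\hat d(s,t)\le(13+2\varepsilon)\mu.\tag{2}$$
We then output SMALL if all estimates are at most $(13+2\varepsilon)\mu$, and LARGE otherwise.

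**Preprocessing.** Let $B^+(s)$ consist of $B(s)$ and its neighbors. For $u\in B^+(s)$, let $f(s,u)$ be the length of a shortest path from $s$ to $u$ whose vertices, except possibly $u$, lie in $B(s)$. These values come from scanning the edges at $B(s)$. Degrees are bounded, so each vertex lies in $\tilde O(Q)$ of the sets $B^+(s)$.

Compute the following, with distances, breaking ties arbitrarily.

- For each vertex $x$, the set $K(x)$ of its $\lceil N^{0.225}\rceil$ nearest vertices.
- A set $A$ of size $\tilde O(N^{0.775})$ meeting every $K(x)$.
- For each vertex $u$, the set $K_A(u)$ of its $\min(|A|,\lceil N^{0.285}\rceil)$ nearest vertices in $A$.
- A set $Z\subseteq A$ of size $\tilde O(N^{0.49})$ meeting every $K_A(u)$, and all distances from $Z$.

The third item uses a result of [RTZ05]: the $b$ nearest members of a given set can be found for all vertices in total time $\tilde O(mb)$. That result is stated for positive weights. To apply it, replace each weight $w$ by $Nw+1$, which only breaks ties between distances. All four items take time $\tilde O(N^{1.49})$.

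Define an $S'\times A$ matrix $W$. For $y\in Z$, let $W(s,y)=d(s,y)$. For other $y\in A$, let
$$W(s,y)=\min\{f(s,u)+d(u,y):u\in B^+(s),\ y\in K_A(u)\},$$
with $\min\emptyset=\infty$. Building $W$ takes time $\tilde O(NQ\cdot N^{0.285})=\tilde O(N^{1.305})$. Obtain $\overline W$ by replacing entries above $13\mu$ by $\infty$ and rounding the others up to multiples of $\varepsilon\mu$.

**The estimate.** Let $\hat d(s,t)$ be the least of the following values.

1. $f(s,u)+f(t,u)$, for $u\in B^+(s)\cap B^+(t)$.
2. $f(s,u)+d(u,x)+w(x,x')+d(x',u')+f(t,u')$, for an edge $xx'$ in either orientation, $u\in K(x)\cap B^+(s)$ and $u'\in K(x')\cap B^+(t)$.
3. $\overline W(s,y)+\overline W(t,y)$, for $y\in A$.

Each value is at least the length of a walk from $s$ to $t$, so $\hat d\ge d$.

Values of types 1 and 2 are enumerated in total time $\tilde O(N\cdot(N^{0.225}Q)^2)=\tilde O(N^{1.49})$. Type 3 needs $O(\varepsilon^{-2})$ Boolean matrix products of shape $|S'|\times|A|\times|S'|$, one for each pair of rounded values. Splitting into square blocks and using $\omega<2.38$ [CW90], each takes time $\tilde O(N^{0.265+0.51\cdot2.38})=O(N^{1.48})$.

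**Proof of (2).** Fix a shortest path from $s$ to $t$, of length at most $11\mu$. Let $u$ be its first vertex outside $B(s)$, or $t$ if there is none. Let $u'$ be its last vertex outside $B(t)$, or $s$ if there is none. Then $f(s,\cdot)$ is the true distance on the path up to $u$, and $f(t,\cdot)$ is the true distance from $u'$ onward.

If $u'$ is at or before $u$, type 1 gives $d(s,t)$. Otherwise $d(s,u)>5\mu$ and $d(u',t)>5\mu$, so $d(u,u')<\mu$. On the subpath from $u$ to $u'$, let $x$ be the last vertex other than $u'$ with $d(u,x)\le\mu/2$, and let $x'$ be its successor. Then $d(x',u')\le\mu/2$.

If $u\in K(x)$ and $u'\in K(x')$, type 2 gives $d(s,t)$. Otherwise assume $u\notin K(x)$; the case $u'\notin K(x')$ is symmetric. Any $y\in A\cap K(x)$ has $d(x,y)\le d(x,u)$. Therefore
$$d(u,y)\le2d(u,x)\le\mu,\qquad d(u',y)\le d(u',x)+d(x,u)<\mu .$$

If $y\in K_A(u)\cap K_A(u')$, then $W(s,y)+W(t,y)\le d(s,u)+2\mu+d(u',t)\le13\mu$.

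Otherwise $y\notin K_A(u'')$ for some $u''\in\{u,u'\}$. Any $y'\in Z\cap K_A(u'')$ has $d(u'',y')\le d(u'',y)\le\mu$. Since $u''$ lies on the shortest path, $W(s,y')+W(t,y')\le d(s,t)+2\mu\le13\mu$.

In both cases rounding adds at most $2\varepsilon\mu$. This proves (2) and Theorem 3. ∎

## 6. What remains open

Theorems 1 and 3 and Proposition 5 are unconditional. Theorem 2 rests on the All-Nodes $k$-Cycle Hypothesis, which we do not know how to derive from $k$-OV or from the hardness of detecting a single cycle. For fixed $\delta$, the directed exponent is determined only to within $\delta/2$. In undirected graphs, it remains open whether time $m^{1+1/k}$ allows a ratio of $2-1/\mathrm{poly}(k)$.
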